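\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\NN{\mathcal N}
\newcommand\CC{\mathcal C}
\newcommand\G{\mathcal G}
\newcommand\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title{On the existence of solitons for nonlinear Schr\"odinger equations\\ in quasi-periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the stationary nonlinear Schr\"odinger equation on $\R^N$ with an analytic quasi-periodic potential and an analytic, superlinear and subcritical nonlinearity, such as the cubic one in dimensions two and three. Ground states need not exist, and for $N\ge2$ it is a long-standing question whether almost periodic equations of this kind have any nonzero $H^1$ solution. We answer it for the analytic quasi-periodic class: for all frequencies and all phases there are infinitely many solutions, with action arbitrarily close to the ground state level. The result holds in every spectral gap and needs no smallness, arithmetic or nondegeneracy condition. In particular, the ground state level always equals the infimum of the action over solutions, and it is attained either for every phase or for almost no phase. The proof rests on the fact that a subanalytic function on a torus cannot decrease along arbitrarily long walks with steps in a finite set. It also applies to quasi-periodic metric graphs.
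\end{abstract}

\section{Introduction}

Localized standing waves of nonlinear Schr\"odinger equations in periodic media are well understood, both below the spectrum and in its gaps; we refer to \cite{Lions,P05,SW} and the references therein. Such waves are also observed in photonic quasicrystals, experimentally \cite{Fr} and numerically \cite{AISP}. In these media, however, translations no longer restore compactness, and a general existence theory has been available only in dimension one.

To fix the setting, let $\T^m=\R^m/2\pi\Z^m$, let $V:\T^m\to\R$, and let $A$ be a real $m\times N$ matrix of frequencies. For every phase $\theta\in\T^m$ we consider
\begin{equation}\label{NLS}
L_\theta u:=-\Delta u+(V_\theta+\lambda)u=f(u),\qquad u\in H^1(\R^N),\qquad V_\theta(x):=V(\theta+Ax).
\end{equation}
We suppose that $A\R^N$ is dense in $\T^m$. This is no restriction, since $V$ can be restricted to the closure of $\theta+A\R^N$, which is a translate of a subtorus. The spectrum of $L_\theta$ is then independent of $\theta$. Our assumptions are:
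\begin{itemize}
\item[(V)] $V$ is real analytic, and $0$ is not in the spectrum of $L_\theta$;
\item[(f)] $f:\R\to\R$ is real analytic, $f(0)=f'(0)=0$, and for some $p\in(2,2^*)$, $q>2$, $C>0$,
\[
|f'(t)|\le C(1+|t|^{p-2}),\qquad f'(t)t^2\ge(q-1)f(t)t>0\quad\text{for } t\ne0 .
\]
\end{itemize}
Here $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ otherwise. The model case is the cubic equation in dimension $N\le3$, with $V_\theta$ any finite sum of plane waves. Other admissible nonlinearities are $t^3(1+t^2)^{(p-4)/2}$, for every $N$ and $p\in(2,2^*)$.

The solutions of \eqref{NLS} are the critical points of the action
\[
J_\theta(u)=\frac12Q_\theta(u)-\int_{\R^N}F(u),\qquad F(t)=\int_0^tf,
\]
where $Q_\theta$ is the quadratic form of $L_\theta$. Let $H^1(\R^N)=E_\theta^+\oplus E_\theta^-$ be the splitting given by the positive and negative parts of the spectrum. All nonzero solutions lie in the Nehari--Pankov manifold
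\[
\NN_\theta=\{u\ne0\mid J_\theta'(u)u=0\text{ and } J_\theta'(u)y=0\text{ for every }y\in E^-_\theta\},
\]
which is the usual Nehari manifold when $L_\theta>0$. We set
\[
c=\inf_{\NN_\theta}J_\theta,\qquad \sigma(\theta)=\inf\{J_\theta(u)\mid u\neq0\text{ solves }\eqref{NLS}\}\in[c,+\infty].
\]
The number $c$ does not depend on $\theta$ (Lemma \ref{const}).

\begin{definition}
An {\em action ground state} is a function $u\in\NN_\theta$ with $J_\theta(u)=c$. A {\em least action solution} is a nonzero solution with $J_\theta(u)=\sigma(\theta)$.
\end{definition}

This terminology is due to De Coster, Dovetta, Galant and Serra \cite{DDGS}, who distinguished four cases:
\begin{itemize}
\item[A1)] $c=\sigma$, and the common level is attained;
\item[A2)] $c=\sigma$, and the common level is not attained;
\item[B1)] $c<\sigma$, and $\sigma$ is attained;
\item[B2)] $c<\sigma$, and $\sigma$ is not attained.
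\end{itemize}
They constructed metric graphs realizing each of them, and asked what happens for domains of $\R^N$. In their examples of A2 and B2, compactness is lost because the medium offers better and better sites further and further away. A quasi-periodic medium can do this with no tuning at all, so it is natural to ask which cases occur for \eqref{NLS}. Here a more basic question comes first, namely whether $\sigma(\theta)$ is finite.

For almost periodic coefficients, concentration--compactness yields a solution of {\em some} equation in the hull (see \cite{BB}), but not of the given one. In dimension one, Serra, Tarallo and Terracini \cite{STT} obtained solutions of the given equation, and Pankov \cite{P15} treated spectral gaps. These arguments exploit the fact that a path going to infinity on the line cannot avoid the almost periods. This is false for $N\ge2$, and the obstruction is real: Spradlin \cite{Sp96} found an almost periodic function of several variables with no local minimum. The results in higher dimension that we know of require symmetry \cite{Sp99}, or hold for dense or generic sets of coefficients \cite{AC,ACM}. To our knowledge, the question has remained open even for the cubic equation in the plane with a general trigonometric potential.

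Our main result settles it for analytic quasi-periodic potentials, in every dimension.

\begin{theorem}\label{main}
Assume {\rm(V)} and {\rm(f)}. For every $\eps>0$ there is a compact set $\CC_\eps\subset H^1(\R^N)\setminus\{0\}$ such that, for every $\theta\in\T^m$ and every $y\in\R^N$, equation \eqref{NLS} has a solution $u$ with
\[
c\le J_\theta(u)<c+\eps,\qquad u(\cdot+y)\in\CC_\eps .
\]
In particular, for every $\theta$ there are infinitely many solutions, and $\sigma(\theta)=c$. The solutions found are local minimizers of $J_\theta$ on $\NN_\theta$, and they have constant sign if $L_\theta>0$ and $\eps\le c$.
\end{theorem}

Thus B1 and B2 never occur. The remaining two cases obey a zero--one law.

\begin{theorem}\label{dich}
Assume {\rm(V)} and {\rm(f)}. The set of phases for which {\rm A1} holds is nonempty, and it is either all of $\T^m$ or a meagre set of measure zero. For every other phase {\rm A2} holds, and there is a sequence of solutions whose actions decrease strictly to $c$.
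\end{theorem}

For a large class of potentials the case can be read off directly.

\begin{theorem}\label{expl}
Let $N\le3$, $f(t)=t^3$ and $L_\theta>0$. Let $V(\theta)=-\sum_{n\in\Z^m}a_n\cos(n\cdot\theta)$ be analytic, with all $a_n\ge0$. Then {\rm A1} holds if $V_\theta$ attains its infimum on $\R^N$, and {\rm A2} holds otherwise.
\end{theorem}

For instance, when $\lambda>3$ the planar equation
\[
-\Delta u+\big(\lambda-\cos x_1-\cos x_2+\cos(\sqrt2\,x_1+\sqrt3\,x_2)\big)u=u^3
\]
has infinitely many positive solutions and no least action solution. Theorems \ref{main} and \ref{dich} also have a counterpart in the setting of \cite{DDGS}, for metric graphs with quasi-periodic edge lengths (Theorem \ref{graphs}).

Let us describe the method. If the ground states of some phase contain an isolated compact set, Theorem \ref{main} follows by perturbation. The difficulty is that they may form unbounded, branching continua, along which the action of a nearby phase could keep decreasing forever. We do not exclude such continua. Instead, we encode the least action available near the origin in a function $\ell(\theta)$. By an analytic Lyapunov--Schmidt reduction, in the spirit of \cite{Si83}, this function can be chosen subanalytic. Moving a wave by a bounded distance changes the phase by a step from a finite set, and a phase at which no step lowers $\ell$ carries a solution. The main new ingredient, Theorem \ref{descent}, states that a subanalytic function on a torus can be lowered only a bounded number of times in a row. Its proof combines Birkhoff recurrence with the definability of Hausdorff limits. Theorem \ref{expl} uses in addition the Fourier rearrangement of Lenzmann and Sok \cite{LS}.

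Analyticity is essential in this approach. Non-analytic nonlinearities, including the powers $|u|^{p-2}u$ with $p$ not an even integer, and general almost periodic potentials are not covered.

\smallskip
Section \ref{sec:prel} collects preliminary material. Section \ref{sec:descent} contains the result on descending walks, and Section \ref{sec:red} the construction of $\ell$. The main theorems are proved in Section \ref{sec:proofs}.

\smallskip
\noindent\textbf{Notation.} We write $H^1=H^1(\R^N)$, with norm $\|\cdot\|$. The norm of $L^r$ is $\|\cdot\|_r$, and $(\cdot,\cdot)$ is the scalar product of $L^2$. The spectral projections onto $E^\pm_\theta$ are $P^\pm_\theta$. Finally, $\NN=\{(\theta,u)\mid u\in\NN_\theta\}$.

\section{Preliminaries}\label{sec:prel}

We begin with the linear operator. By (V), there is $\delta_0>0$, independent of $\theta$, such that
\begin{equation}\label{coerc}
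\pm Q_\theta(u)\ge\delta_0\|u\|^2\qquad\text{for }u\in E^\pm_\theta ,
\end{equation}
and $L_\theta:H^1\to H^{-1}$ is an isomorphism. Let $X=L^2\cap L^\infty$. By interior elliptic estimates, for $\zeta$ outside the spectrum, $(L_\theta-\zeta)^{-1}$ is bounded from $X$ to $H^2\cap W^{1,\infty}$. The map $\theta\mapsto V_\theta\in L^\infty$ is analytic. The Neumann series and the Riesz formula for $P^-_\theta$ therefore show that $L_\theta^{-1}$ and $P_\theta^\pm$ are analytic in $\theta$ as operators on $X$. They also show that $P^\pm_\theta$ is norm continuous in $\theta$ as an operator on $H^1$.

By (f), $J_\theta$ is of class $C^2$ on $H^1$, and $J''_\theta(u)$ is continuous in $(\theta,u)$ and bounded on bounded sets. By standard regularity, every solution belongs to $X$ and vanishes at infinity. Translations act by
\begin{equation}\label{cov}
J_{\theta+Ax}(u(\cdot+x))=J_\theta(u),\qquad u\in\NN_\theta\iff u(\cdot+x)\in\NN_{\theta+Ax}.
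\end{equation}
Set $\Lambda(t)=\frac12f(t)t-F(t)$. Assumption (f) gives $f(t)t\ge qF(t)>0$ for $t\ne0$, so that
\begin{equation}\label{Lam}
J_\theta(u)=\int\Lambda(u)\quad\text{on }\NN_\theta,\qquad \Lambda(t)\ge\Big(\frac12-\frac1q\Big)f(t)t .
\end{equation}
Moreover $|f(t)|^2\le Cf(t)t$ for $|t|\le1$, and $|f(t)|^{p/(p-1)}\le Cf(t)t$ for $|t|\ge1$. Hence, for every measurable $D\subset\R^N$,
\begin{equation}\label{dual}
\|f(u)\mathbf 1_D\|_{H^{-1}}\le C\big(I^{1/2}+I^{1-1/p}\big),\qquad I=\int_Df(u)u .
\end{equation}

The next lemma is known for periodic potentials \cite{P05,SW}. We give the proof because we need uniformity in $\theta$.

\begin{lemma}\label{neh}
There is $\delta>0$ such that the following holds for every $\theta$.
\begin{itemize}
\item[1)] $\NN_\theta$ is nonempty and closed, and $\|u\|\ge\delta$, $\int f(u)u\ge\delta$ on $\NN_\theta$. The sets $\NN_\theta\cap\{J_\theta\le M\}$ are bounded, uniformly in $\theta$.
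\item[2)] If $u\in\NN_\theta$ and $h=tu+y$ with $t\in\R$, $y\in E^-_\theta$, then
\begin{equation}\label{neg}
J_\theta''(u)[h,h]\le-\delta(t^2+\|y\|^2).
\end{equation}
\item[3)] $\NN_\theta$ is a $C^1$ manifold, and $\|J'_\theta(u)\|\le C_M\|J_\theta'(u)|_{T_u\NN_\theta}\|$ if $u\in\NN_\theta$ and $J_\theta(u)\le M$. In particular, local minimizers of $J_\theta$ on $\NN_\theta$ solve \eqref{NLS}.
\end{itemize}
\end{lemma}

\begin{proof}
{\em 1)} Fix $e\in E^+_\theta\setminus\{0\}$. On $\R e\oplus E^-_\theta$ the functional $J_\theta$ is weakly upper semicontinuous and has positive supremum. Its nonnegativity set in this space is bounded. Indeed, if $J_\theta(u_n)\ge0$ and $\|u_n\|\to\infty$, then $u_n/\|u_n\|$ has a nonzero weak limit point by \eqref{coerc}. Fatou's lemma then gives $\int F(u_n)/\|u_n\|^2\to\infty$ along a subsequence, a contradiction. So the supremum is attained, necessarily at a point of $\NN_\theta$.

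If $u\in\NN_\theta$, then $J'_\theta(u)P_\theta^\pm u=0$, and \eqref{coerc} yields $\|u\|\le C\|f(u)\|_{H^{-1}}$. Since $|f(t)|\le\eta|t|+C_\eta|t|^{p-1}$ for every $\eta>0$, this bounds $\|u\|$ from below, so that $\NN_\theta$ is closed. The remaining claims follow from \eqref{dual} and \eqref{Lam}.

{\em 2)} Let $a=f(u)/u\ge0$, with $a=0$ where $u=0$. Since $u\in\NN_\theta$, we have $Q_\theta(h)=Q_\theta(y)+\int a(h^2-y^2)$. As $f'(u)\ge(q-1)a$,
\[
J_\theta''(u)[h,h]\le Q_\theta(y)-\int a\big(y^2+(q-2)h^2\big)\le Q_\theta(y)-\frac{q-2}{q-1}\,t^2\int f(u)u .
\]
We conclude by {\em 1)} and \eqref{coerc}, reducing $\delta$.

{\em 3)} Away from the origin, $\NN_\theta$ is the zero set of
\[
\Xi(v)=\big(J_\theta'(v)v,\;J_\theta'(v)|_{E^-_\theta}\big)\in\R\times(E^-_\theta)^* .
\]
On $Y=\R u\oplus E^-_\theta$, the derivative $D\Xi(u)$ is represented by the form $J''_\theta(u)|_Y$. By \eqref{neg} it is an isomorphism from $Y$ onto $\R\times(E^-_\theta)^*$, with inverse bounded in terms of $M$. Thus $\NN_\theta$ is a manifold and $H^1=T_u\NN_\theta\oplus Y$, with projections bounded in terms of $M$. Since $J_\theta'(u)$ vanishes on $Y$, the estimate follows.
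\end{proof}

\begin{lemma}\label{const}
The level $c(\theta)=\inf_{\NN_\theta}J_\theta$ is a positive constant $c$.
\end{lemma}

\begin{proof}
Positivity follows from Lemma \ref{neh} and \eqref{Lam}. Let $u\in\NN_\theta$. For $\theta'$ close to $\theta$, the projection $P^-_{\theta'}$ maps $E^-_\theta$ onto $E^-_{\theta'}$. By \eqref{neg} and the implicit function theorem, the function $(t,y)\mapsto J_{\theta'}(tu+P^-_{\theta'}y)$ has a critical point in $\R\times E^-_\theta$ that tends to $(1,0)$ as $\theta'\to\theta$. This gives points of $\NN_{\theta'}$ converging to $u$, so $c(\cdot)$ is upper semicontinuous. By \eqref{cov} it is constant on each of the dense sets $\theta+A\R^N$. Hence it is constant.
\end{proof}

For $k\in\Z^N$ let $\nu_k(u)=\|u\|_{L^2(k+[0,1]^N)}$. We call $u\ne0$ {\em centered} if $\nu_0(u)=\max_k\nu_k(u)$. Every $u\ne0$ has a centered translate $u(\cdot+k)$ with $k\in\Z^N$.

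\begin{proposition}\label{comp}
Let $(\theta_n,u_n)\in\NN$, with $u_n$ centered and $J_{\theta_n}(u_n)\to c$. Then a subsequence converges in $\T^m\times H^1$ to a pair $(\theta,u)$, where $u$ is a centered action ground state for the phase $\theta$.
\end{proposition}

\begin{proof}
By Ekeland's principle and Lemma \ref{neh}, there are $v_n\in\NN_{\theta_n}$ with
\[
\|v_n-u_n\|\to0,\qquad J_{\theta_n}(v_n)\to c,\qquad J'_{\theta_n}(v_n)\to0 .
\]
Up to a subsequence, $\theta_n\to\theta$ and $v_n\rightharpoonup u$, where $u$ solves \eqref{NLS}. If $u=0$, then $\max_k\nu_k(u_n)=\nu_0(u_n)\to0$. Lions' lemma \cite{Lions} gives $\|u_n\|_p\to0$, and then $\int f(u_n)u_n\to0$, against Lemma \ref{neh}. Hence $u\in\NN_\theta$, and by Fatou's lemma
\[
c\le\int\Lambda(u)\le\lim_n\int\Lambda(v_n)=c .
\]
It follows that $\Lambda(v_n)\to\Lambda(u)$ in $L^1$. By \eqref{Lam} and \eqref{dual}, $f(v_n)\mathbf 1_{\{|x|>\rho\}}$ is small in $H^{-1}$ for large $\rho$, uniformly in $n$. Together with Rellich's theorem, this gives $f(v_n)\to f(u)$ in $H^{-1}$. Since $L_\theta v_n=f(v_n)+o(1)$ in $H^{-1}$, we obtain $v_n\to u$ in $H^1$.
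\end{proof}

Finally we recall what we need from real analytic geometry. A bounded subset of a Euclidean space is called {\em tame} if it is subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. A bounded function is tame if its graph is. We regard $\T^m$ as $(S^1)^m\subset\R^{2m}$, so that the group law is tame. The following facts can be found in \cite{vdD,vdDM}.
\begin{itemize}
\item[(T1)] A function analytic near a compact box is tame on that box. A bounded set defined from tame sets by a first order formula is tame.
\item[(T2)] Tame sets are locally connected and have an integer dimension, with $\dim\emptyset=-\infty$. The dimension of a finite union is the largest of the dimensions. If $D\neq\emptyset$ is tame, then $\dim\overline D=\dim D$ and $\dim(\overline D\setminus D)<\dim D$. A tame subset of $\T^m$ with empty interior is nowhere dense and has measure zero.
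\end{itemize}
We also use the theorem on Hausdorff limits \cite{LSp,vdD05}, which goes back to Marker and Steinhorn \cite{MS}.
\begin{itemize}
\item[(T3)] Let $(B_t)_t$ be the fibers of a tame subset of $\R^a\times\R^b$, and suppose they are compact. If nonempty fibers $B_{t_j}$ converge in the Hausdorff distance to a compact set $B$, then $B$ is tame and $\dim B\le\liminf_j\dim B_{t_j}$.
\end{itemize}

\section{A general result on descending walks}\label{sec:descent}

This section is independent of the differential equation. Let $\ell:\T^m\to\R$ and let $\Gamma\subset\T^m$ be finite. A {\em descending walk of length $n$} is a sequence $\theta_0,\dots,\theta_n$ with
\[
\theta_{i+1}-\theta_i\in\Gamma,\qquad\ell(\theta_{i+1})<\ell(\theta_i)\qquad\text{for }0\le i<n .
\]

\begin{theorem}\label{descent}
If $\ell$ is tame, there is $K=K(\ell,\Gamma)$ such that every descending walk has length at most $K$.
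\end{theorem}

No continuity of $\ell$ and no arithmetic condition on $\Gamma$ are assumed. We first extract a recurrent pattern from long walks.

\begin{lemma}\label{rec}
Suppose that there are descending walks of every length. Then there are points $(\gamma_i)_{i\ge0}$ in $\T^m$ and integers $n_k\to\infty$ such that
\begin{itemize}
\item[1)] for every $n$ there is $\theta\in\T^m$ with $\ell(\theta+\gamma_0)>\ell(\theta+\gamma_1)>\dots>\ell(\theta+\gamma_n)$;
\item[2)] for every $i$, $\gamma_{i+n_k}\to\gamma_i$ as $k\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of sequences $\omega=(\omega_i)_{i\ge0}$ in $\Gamma$ each of whose finite initial segments is the list of steps of some descending walk. This set is compact in the product topology and invariant under the shift $S$. It is nonempty by K\"onig's lemma.

The map $T(\omega,\phi)=(S\omega,\phi+\omega_0)$ is continuous on the compact space $\Sigma\times\T^m$. By Birkhoff's recurrence theorem, there are $(\omega,\phi)$ and $n_k\to\infty$ with $T^{n_k}(\omega,\phi)\to(\omega,\phi)$. Set $\gamma_0=0$ and $\gamma_i=\omega_0+\dots+\omega_{i-1}$. Property {\em 1)} holds because $\omega\in\Sigma$. Moreover $\gamma_{n_k}\to0$ and $S^{n_k}\omega\to\omega$. Hence, for fixed $i$ and large $k$, we have $\gamma_{i+n_k}=\gamma_{n_k}+\gamma_i$, which gives {\em 2)}.
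\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Suppose not, and take $(\gamma_i)$ from Lemma \ref{rec}. Among the tame subsets of $\T^m$ that contain all the $\gamma_i$, choose one, $Z$, of least dimension. We will find another one of smaller dimension.

For $\theta\in\T^m$ and $t$ in the range of $\ell$, set
\[
D_{\theta,t}=\{\gamma\in Z\mid\ell(\theta+\gamma)<t\}.
\]
Let $B_{\theta,t}$ be the closure in $\T^m$ of the boundary of $D_{\theta,t}$ relative to $Z$. By (T1), the $B_{\theta,t}$ are the compact fibers of a tame set. The relative boundary of a tame set $D\subset Z$ is contained in $(\overline D\setminus D)\cup(\overline{D'}\setminus D')$, where $D'=Z\setminus D$. So (T2) gives
\begin{equation}\label{dimdrop}
\dim B_{\theta,t}<\dim Z .
\end{equation}

Fix $j\ge1$. For each $i\le j$, choose a connected neighborhood $U_i$ of $\gamma_i$ in $Z$ of diameter less than $1/j$. By {\em 2)}, there is $n>j$ such that $\gamma_{i+n}\in U_i$ for all $i\le j$. By {\em 1)}, there is $\theta_j$ such that $\ell(\theta_j+\gamma_i)$ is strictly decreasing for $0\le i\le j+n$. Put $t_j=\ell(\theta_j+\gamma_j)$. Then
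\[
\gamma_i\notin D_{\theta_j,t_j},\qquad\gamma_{i+n}\in D_{\theta_j,t_j}\qquad\text{for every }i\le j .
\]
Since $U_i$ is connected and contains both points, it meets $B_{\theta_j,t_j}$. Thus $B_{\theta_j,t_j}\ne\emptyset$ and
\[
\operatorname{dist}(\gamma_i,B_{\theta_j,t_j})<1/j\qquad\text{for every }i\le j .
\]
A subsequence of $(B_{\theta_j,t_j})_j$ converges in the Hausdorff distance to a compact set $B$, which therefore contains every $\gamma_i$. By (T3) and \eqref{dimdrop}, $B$ is tame and $\dim B<\dim Z$. This contradicts the choice of $Z$.
\end{proof}

\section{Reduction to a function on the torus}\label{sec:red}

The goal of this section is the following result.

\begin{theorem}\label{red}
There are $\eps_0>0$, a compact set $\CC\subset H^1\setminus\{0\}$ and a tame function $\ell:\T^m\to[c,c+\eps_0]$ such that
\begin{itemize}
\item[1)] if $v\in\NN_\theta$ is centered, then $\ell(\theta)\le J_\theta(v)$;
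\item[2)] if $\ell(\theta)<c+\eps_0$, then $\ell(\theta)=J_\theta(u)$ for some $u\in\NN_\theta\cap\CC$;
\item[3)] for every $\eps>0$, the set $\{\ell<c+\eps\}$ has nonempty interior.
\end{itemize}
\end{theorem}

It is obtained by patching finite dimensional families, which exist near every ground state however degenerate it is.

\begin{lemma}\label{chart}
Let $u_0$ be an action ground state for the phase $\theta_0$. There are $n\ge0$, a compact box $D\subset\T^m\times\R^n$ centered at $(\theta_0,0)$ with nonempty interior, a continuous map $U:D\to H^1$, and a neighborhood $\mathcal O$ of $(\theta_0,u_0)$ in $\T^m\times H^1$, such that
\begin{itemize}
\item[1)] $U(\theta_0,0)=u_0$, and $U(\theta,z)\in\NN_\theta$ for all $(\theta,z)\in D$;
\item[2)] $\Phi(\theta,z):=J_\theta(U(\theta,z))$ extends analytically to a neighborhood of $D$;
\item[3)] for every $(\theta,v)\in\NN\cap\mathcal O$ there is $z$ with $(\theta,z)\in D$ and $\Phi(\theta,z)\le J_\theta(v)$.
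\end{itemize}
\end{lemma}

\begin{proof}
Write $L$, $P^\pm$, $E^\pm$ for the objects at $\theta_0$, and $B=J''_{\theta_0}(u_0)$.

\smallskip
\noindent{\em Step 1: a subspace on which the action is convex.}
Since $f'(u_0)$ is bounded and vanishes at infinity, the form $w\mapsto\int f'(u_0)w^2$ is weakly continuous on $H^1$. Hence there are finitely many $\psi_j\in C_c^\infty$ such that
\[
\int f'(u_0)w^2\le\frac{\delta_0}2\|w\|^2\qquad\text{whenever }(\psi_j,w)=0\text{ for all }j .
\]
The functions $P^+u_0$ and $P^+\psi_j$ span a finite dimensional subspace of $E^+\cap X$. Since $(P^+u_0,u_0)>0$, this subspace has a basis $g_0,\dots,g_n$ with $(g_0,u_0)=1$ and $(g_i,u_0)=0$ for $i\ge1$. Set
\[
W_\theta=\{w\in E^+_\theta\mid(g_i,w)=0\text{ for }0\le i\le n\}.
\]
By \eqref{coerc}, $B[w,w]\ge\frac{\delta_0}2\|w\|^2$ on $W_{\theta_0}$. If $w\in W_\theta$, then $P^+w\in W_{\theta_0}$ and $\|w-P^+w\|\le\|P^+_\theta-P^+\|\,\|w\|$. Therefore
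\begin{equation}\label{convex}
J_\theta''(u)[w,w]\ge0\qquad\text{for all }w\in W_\theta\text{ and all }(\theta,u)\text{ near }(\theta_0,u_0).
\end{equation}

\smallskip
\noindent{\em Step 2: the analytic family.}
For $z\in\R^n$ and $1\le i\le n$, let $h_i=h_i(\theta,z)=P^+_\theta(g_i-z_ig_0)$. Consider the system
\begin{equation}\label{sys}
u-L_\theta^{-1}\Big(f(u)+\sum_{i=1}^n\mu_ih_i\Big)=0,\qquad(h_i,u)=0\quad(1\le i\le n),
\end{equation}
for $(u,\mu)\in X\times\R^n$. The map $u\mapsto f(u)$ is analytic on $X$, because $f$ is analytic and $f(0)=0$. So the left hand sides of \eqref{sys} are analytic in $(u,\mu,\theta,z)$, and they vanish at $(u_0,0,\theta_0,0)$.

The operator $\varphi\mapsto L^{-1}(f'(u_0)\varphi)$ is compact on $X$. Indeed, it is compact into $L^2$ because $f'(u_0)$ vanishes at infinity, and it is bounded into $W^{1,\infty}$; compactness into $L^\infty$ follows by interpolation. Hence the derivative of \eqref{sys} with respect to $(u,\mu)$ at the base point is a compact perturbation of the identity.

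We check that this derivative is injective. If $(\varphi,\mu)$ is in its kernel, then $L\varphi-f'(u_0)\varphi=\sum_{i\ge1}\mu_ig_i$, and $\varphi$ belongs to
\[
Y=\{\psi\in H^1\mid(g_i,\psi)=0\text{ for }1\le i\le n\}=(\R u_0\oplus E^-)\oplus W_{\theta_0}.
\]
In particular $B[\varphi,\psi]=0$ for all $\psi\in Y$. Write $\varphi=h+w$ according to this splitting and take $\psi=w-h$. We get $B[w,w]-B[h,h]=0$, so $h=w=0$ by Step 1 and \eqref{neg}. Then $\mu=0$, since the $g_i$ are independent.

The analytic implicit function theorem now gives a solution $u=U(\theta,z)$, $\mu=\mu(\theta,z)$ of \eqref{sys}, analytic with values in $X\times\R^n$ near a small box $D$. By \eqref{sys}, $U$ is also continuous with values in $H^1$, and
\begin{equation}\label{mult}
J'_\theta(U)\psi=\sum_{i=1}^n\mu_i(h_i,\psi)\qquad\text{for all }\psi\in H^1.
\end{equation}
The right hand side vanishes for $\psi=U$ and for $\psi\in E^-_\theta$, which proves {\em 1)}. By \eqref{Lam}, $\Phi=\int\Lambda(U)$. Since $\Lambda(t)/t^2$ is analytic, the functional $u\mapsto\int\Lambda(u)$ is analytic on $X$, and {\em 2)} follows.

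\smallskip
\noindent{\em Step 3: comparison of the actions.}
Let $(\theta,v)\in\NN$ be close to $(\theta_0,u_0)$. Write $\alpha_i(\psi)=(g_i,P^+_\theta\psi)$ and define
\[
z_i=\frac{\alpha_i(v)}{\alpha_0(v)},\qquad u=U(\theta,z),\qquad t=\frac{\alpha_0(u)}{\alpha_0(v)} .
\]
By \eqref{sys}, $\alpha_i(u)=z_i\alpha_0(u)$ for $i\ge1$, so that $\alpha_i(u-tv)=0$ for $0\le i\le n$. Thus
\[
u=tv+y+w,\qquad y=P^-_\theta(u-tv)\in E^-_\theta,\qquad w=P^+_\theta(u-tv)\in W_\theta .
\]
As $(\theta,v)\to(\theta_0,u_0)$, we have $z\to0$, $t\to1$, and $u\to u_0$, $y\to0$, $w\to0$ in $H^1$.

By \eqref{mult}, $J_\theta'(u)w=0$, so \eqref{convex} gives $J_\theta(u)\le J_\theta(u-w)$. Next, $u-w=v+h$ with $h=(t-1)v+y$. We have $J_\theta'(v)h=0$, because $v\in\NN_\theta$. By \eqref{neg} and the continuity of $J''$ at $(\theta_0,u_0)$, the functional $J_\theta$ is concave on the segment from $v$ to $v+h$. Hence
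\[
\Phi(\theta,z)=J_\theta(u)\le J_\theta(v+h)\le J_\theta(v)
\]
whenever $(\theta,v)$ lies in a sufficiently small neighborhood $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Let $\mathcal K$ be the set of pairs $(\theta,u)$ such that $u$ is a centered action ground state for the phase $\theta$. By \eqref{cov}, Lemma \ref{const} and Proposition \ref{comp}, $\mathcal K$ is nonempty and compact. Cover it with the interiors of finitely many neighborhoods $\mathcal O_1,\dots,\mathcal O_r$ given by Lemma \ref{chart}, with associated $D_j$, $U_j$, $\Phi_j$. By Proposition \ref{comp} again, there is $\eps_0>0$ such that every $(\theta,v)\in\NN$ with $v$ centered and $J_\theta(v)<c+\eps_0$ lies in some $\mathcal O_j$. Define
\[
\CC=\bigcup_{j}U_j(D_j),\qquad
\ell(\theta)=\min\Big(\{c+\eps_0\}\cup\big\{\Phi_j(\theta,z)\mid1\le j\le r,\ (\theta,z)\in D_j\big\}\Big).
\]
The minimum exists by compactness, and $\ell$ is tame by (T1). Part {\em 1)} of Lemma \ref{chart} gives $\ell\ge c$ and property {\em 2)}, while part {\em 3)} gives property {\em 1)}. Finally, $\ell(\theta)\le\Phi_1(\theta,0)$ near the center of $D_1$, where the continuous function $\Phi_1$ takes the value $c$. This proves {\em 3)}.
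\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Existence of solutions}

Let $\eps_0$, $\CC$ and $\ell$ be as in Theorem \ref{red}. We first show that a discrete minimality condition on $\ell$ produces a solution.

\begin{lemma}\label{stop}
There is $R>0$ with the following property. If
\[
\ell(\theta)<c+\eps_0\qquad\text{and}\qquad\ell(\theta)\le\ell(\theta+Ak)\quad\text{for all }k\in\Z^N\text{ with }|k|\le R,
\]
then $J_\theta$ has a local minimizer $u\in\CC$ on $\NN_\theta$, with $J_\theta(u)=\ell(\theta)$.
\end{lemma}

\begin{proof}
Since $\CC$ is compact and does not contain $0$, there are $\eta,R>0$ such that every $u\in\CC$ satisfies
\[
\max_k\nu_k(u)\ge3\eta,\qquad\nu_k(u)<\eta\quad\text{for }|k|>R .
\]
Take $u\in\NN_\theta\cap\CC$ with $J_\theta(u)=\ell(\theta)$, and let $v\in\NN_\theta$ with $\|v-u\|<\eta$. Then $\nu_k(v)$ is maximal at some $k$ with $|k|\le R$. The function $v(\cdot+k)$ is centered and belongs to $\NN_{\theta+Ak}$. By Theorem \ref{red} and \eqref{cov},
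\[
J_\theta(v)=J_{\theta+Ak}(v(\cdot+k))\ge\ell(\theta+Ak)\ge\ell(\theta)=J_\theta(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cov} it suffices to treat $y=0$, and we may assume $\eps\le\eps_0$. Let $K$ be given by Theorem \ref{descent} for $\ell$ and
\[
\Gamma=\{Ak\mid k\in\Z^N,\ |k|\le R\}.
\]
The set $\{\ell<c+\eps\}$ has nonempty interior, $A\R^N$ is dense and $\T^m$ is compact. So there is $\rho>0$ such that for every $\theta$ we can find $x_0$ with $|x_0|\le\rho$ and $\ell(\theta+Ax_0)<c+\eps$.

Starting from $\theta+Ax_0$, make steps in $\Gamma$ that strictly lower $\ell$, for as long as this is possible. After at most $K$ steps we reach a phase $\theta+Ax$, with $|x|\le\rho+KR$, that satisfies the assumptions of Lemma \ref{stop}. Let $u_*\in\CC$ be the corresponding local minimizer. By \eqref{cov}, $u=u_*(\cdot-x)$ is a local minimizer of $J_\theta$ on $\NN_\theta$, with $J_\theta(u)<c+\eps$. By Lemma \ref{neh} it solves \eqref{NLS}. It belongs to the compact set
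\[
\CC_\eps=\{v(\cdot-x)\mid v\in\CC,\ |x|\le\rho+KR\}.
\]

Since $\eps$ is arbitrary, $\sigma(\theta)=c$. As $|y|\to\infty$, the solutions obtained tend weakly to zero while their norms stay away from zero, so there are infinitely many of them. Finally, let $L_\theta>0$. The positive and negative parts of a sign-changing solution both lie in $\NN_\theta$, so its action is at least $2c$. This proves the last claim.
\end{proof}

\subsection{The zero--one law}

\begin{proof}[Proof of Theorem \ref{dich}]
The set $S=\{\ell=c\}$ is tame. It is nonempty, because centered ground states exist for some phase. By Theorem \ref{red} and \eqref{cov}, the set $\Omega$ of phases having a ground state equals $S+A\Z^N$, and it is invariant under translations by $A\R^N$.

If $S$ has an interior point, then $\Omega=\T^m$ by density. Otherwise, by (T2), $\Omega$ is a countable union of nowhere dense null sets. For $\theta\notin\Omega$, no solution has action $c$, whereas $\sigma(\theta)=c$ by Theorem \ref{main}. This is case A2, and it provides the required sequence.
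\end{proof}

\subsection{Potentials with nonpositive Fourier coefficients}

\begin{proof}[Proof of Theorem \ref{expl}]
We claim that, if the phase $\theta$ has a ground state, then $V_\theta$ is a translate of $V_0$. The argument adapts the rearrangement method of \cite{LS}.

Let $u$ be such a ground state. We may take $u>0$. It minimizes $Q_\theta(u)/\|u\|_4^2$, and the minimum $2\sqrt c$ is the infimum of this quotient for every phase. Moreover $u$ decays exponentially, being an eigenfunction of $L_\theta-u^2$ below the essential spectrum \cite{Si82}. Hence its unitary Fourier transform $\hat u$ is continuous, with $\hat u(0)>0$.

Define the real function $v\in H^1$ by $\hat v=|\hat u|$. Then
\[
\|v\|_2=\|u\|_2,\qquad\|\nabla v\|_2=\|\nabla u\|_2,\qquad\hat v*\hat v\ge|\hat u*\hat u| .
\]
The last inequality gives $\|v\|_4\ge\|u\|_4$. For all $\xi\in\R^N$ and $\beta\in\R$ it also gives
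\[
\int\cos(\xi\cdot x+\beta)u^2\le(\hat v*\hat v)(\xi)=\int\cos(\xi\cdot x)v^2 .
\]
Since $a_n\ge0$, we get $Q_0(v)\le Q_\theta(u)$. By minimality, $Q_0(v)=Q_\theta(u)$ and $\|v\|_4=\|u\|_4$. Thus $v$ is a ground state for the phase $0$, and $\hat v*\hat v=|\hat u*\hat u|$ everywhere, by continuity.

Taking the Fourier transform of $L_0v=v^3$, and using $a_n\ge0$ again, we find
\[
(|\xi|^2+\lambda)\hat v\ge(2\pi)^{-N}\,\hat v*\hat v*\hat v .
\]
So if $\hat v>0$ on the ball $B_r(0)$, then $\hat v>0$ on $B_{3r}(0)$. Hence $\hat u$ never vanishes, and $\chi=\hat u/|\hat u|$ is continuous, with $\chi(0)=1$.

The identity $\hat v*\hat v=|\hat u*\hat u|$ now says that $\chi(\xi')\chi(\xi-\xi')$ does not depend on $\xi'$. Therefore $\chi$ is a character of $\R^N$, and $v=u(\cdot+x_0)$ for some $x_0$. This positive function solves the equation with both potentials $V_0$ and $V_\theta(\cdot+x_0)$, so they coincide. The claim is proved.

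By Theorem \ref{dich}, some phase has a ground state. By the claim and \eqref{cov}, a ground state exists exactly when $V_\theta$ is a translate of $V_0$. On the other hand, $\inf V_\theta=\min V=-\sum a_n$ by density. This value is attained at $x_0$ if and only if $\cos(n\cdot(\theta+Ax_0))=1$ whenever $a_n>0$, that is, if and only if $V_\theta(\cdot+x_0)=V_0$. In all other cases A2 holds, by Theorem \ref{dich}.
\end{proof}

\subsection{Quasi-periodic metric graphs}

Let $\G$ be a connected graph on which $\Z^N$ acts freely by automorphisms, with finitely many orbits of edges, represented by $e_1,\dots,e_s$. Let $b_1,\dots,b_s:\T^m\to(0,\infty)$ be analytic, and let $A\Z^N$ be dense in $\T^m$. We denote by $\G_\theta$ the metric graph in which the edge $k\cdot e_j$ has length $b_j(\theta+Ak)$. On $\G_\theta$ we consider
\[
u''+f(u)=\lambda u,\qquad\lambda>0,
\]
with continuity and Kirchhoff conditions at the vertices. The ground state level $c_\lambda(\G_\theta)$ and the least action level $\sigma_\lambda(\G_\theta)$ are defined as above.

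\begin{theorem}\label{graphs}
Let $f$ satisfy {\rm(f)} with any $p>2$; for instance, $f(t)=|t|^{p-2}t$ with $p\ge4$ an even integer. Then $\sigma_\lambda(\G_\theta)=c_\lambda(\G_\theta)$ for every $\theta$. The common level is attained either for all phases, or for a nonempty meagre set of phases of measure zero.
\end{theorem}

\begin{proof}
Rescale every edge to unit length. The action becomes
\[
J_\theta(u)=\int_\G\frac{(u')^2}{2b_\theta}+b_\theta\Big(\frac\lambda2u^2-F(u)\Big)
\]
on the fixed space $H^1(\G)$ of the equilateral graph, where $b_\theta=b_j(\theta+Ak)$ on $k\cdot e_j$. The identities \eqref{cov} hold for $x\in\Z^N$. The previous proofs apply with the following changes.

The quadratic part is coercive, so $E^-_\theta=\{0\}$ and $P^+_\theta$ is the identity. It defines isomorphisms $L_\theta:H^1(\G)\to H^1(\G)^*$ that are analytic in $\theta$. The functions $f(u)$, $f'(u)$ and $\Lambda(u)$ are multiplied by $b_\theta$, which is analytic in $\theta$ with values in $L^\infty$ and bounded away from zero. Since $H^1(\G)$ embeds in $L^2\cap L^\infty$ and its elements vanish at infinity, we take $X=H^1(\G)$ in Lemma \ref{chart}, with the $\psi_j$ in $H^1(\G)$.

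The unit cubes are replaced by the translates of $e_1\cup\dots\cup e_s$. Lions' lemma is replaced by the inequalities
\[
\|u\|_p^p\le\|u\|_\infty^{p-2}\|u\|_2^2,\qquad\|u\|_\infty^2\le C\|u\|\max_k\nu_k(u).
\]
Finally, the density of $A\Z^N$ is used wherever that of $A\R^N$ was.
\end{proof}

\end{document}
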